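\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{\textbf{KPZ Exponents for Helical Domain Walls in the Heisenberg-Ising Spin-$\frac12$ Chain}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kardar--Parisi--Zhang exponents occur in the unitary dynamics of the Heisenberg-Ising (XXZ) spin-$\frac12$ chain with anisotropy $\Delta=\cos\gamma$. In a stationary spin-helix state, the magnetization carried across the characteristic ray up to time $t$ has variance $t^{2/3+o(1)}$, for almost every $\Delta\in(-1,1)$. If $\gamma/\pi$ is badly approximable, the variance has exact order $t^{2/3}$. In that case we also find the scaling limits of the variance and of the profile of a weak helical domain wall. They are indexed by planar lattices. The proof uses the Bethe Ansatz for the exclusion process with asymmetry parameter on the unit circle. The resulting small denominators are handled by a contour deformation that follows the continued fraction of $\gamma/\pi$.
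\end{abstract}

\section{Introduction}

We study the XXZ spin-$\frac12$ chain on $\Z$ with anisotropy $\Delta=\cos\gamma$, $0<\gamma<\pi$, started from the product state
\[
\bigotimes_{j\in\Z}\Big(\sqrt{1-\rho_j}\,|\!\downarrow\rangle+e^{-i\gamma j}\sqrt{\rho_j}\,|\!\uparrow\rangle\Big),
\qquad \rho_j=\begin{cases}\rho_-,&j\le0,\\ \rho_+,&j\ge1.\end{cases}
\]
We call this a \emph{helical domain wall}. The choice $(\rho_-,\rho_+)=(0,1)$ is the domain wall of Saenz, Tracy and Widom \cite{STW}. The choice $\rho_-=\rho_+$ is the \emph{spin helix}. It is stationary \cite{GZ,PZK} and has been realized with cold atoms \cite{J}.

The work \cite{STW} starts from the similarity between the XXZ Hamiltonian and the generator of the asymmetric simple exclusion process (ASEP) \cite{GS}. Behind it is the question whether the Kardar--Parisi--Zhang (KPZ) fluctuations of ASEP have a counterpart in the interacting quantum chain. For $|\Delta|<1$ the jump rates are complex, and their ratio $\tau=e^{2i\gamma}$ lies on the unit circle. Probabilistic couplings are then unavailable, and the contour integral formulas contain the small denominators $1-\tau^n$. We show that the KPZ exponents nevertheless hold in the spin helix for almost every $\Delta\in(-1,1)$.

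\subsection{Two-Point Functions}

Fix $0<\rho<1$ and let $\langle\cdot\rangle$ denote expectation in the helix $\Omega$ with $\rho_\pm=\rho$. Put
\[
\eta_j=\tfrac12(1+\sigma^3_j),\qquad \chi=\rho(1-\rho),\qquad v=2(1-2\rho)\sin\gamma .
\]
The magnetization carried across the segment from $(0,0)$ to $(x,t)$, and its variance, are
\[
J(x,t)=\sum_{j>x}\eta_j(t)-\sum_{j>0}\eta_j(0),\qquad V(x,t)=\langle J(x,t)^2\rangle-\langle J(x,t)\rangle^2 .
\]
The function $V$ determines the real part of the two-point function $S(x,t)=\langle\eta_x(t)\eta_0\rangle-\rho^2$. It also determines the profile of the wall $\rho_\pm=\rho\pm\varepsilon$ to first order in $\varepsilon$:
\begin{gather*}
V(x+1,t)-2V(x,t)+V(x-1,t)=2\re S(x,t),\tag{1.1}\\
\partial_\varepsilon\langle\eta_x(t)\rangle_{\rho-\varepsilon,\rho+\varepsilon}\big|_{\varepsilon=0}=\chi^{-1}\big(V(x,t)-V(x-1,t)\big).\tag{1.2}
\end{gather*}
An irrational number is \emph{badly approximable} if its partial quotients are bounded. Quadratic irrationals are examples.

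\medskip\noindent\textsc{Theorem 1.} Let $\gamma/\pi$ be badly approximable. There are $c,C>0$ such that, for all large $t$ and all $x\in\Z$,
\[
c\,\big(t^{2/3}+|x-vt|\big)\le V(x,t)\le C\big(t^{2/3}+|x-vt|\big).
\]

\noindent\textsc{Theorem 2.} For Lebesgue almost every $\Delta\in(-1,1)$ and every $0<\rho<1$,
\[
\lim_{t\to\infty}\frac{\log V(\lfloor vt\rfloor,t)}{\log t}=\frac23 .
\]

Some condition on $\gamma$ is needed. At $\Delta=0$ the total spin current is conserved and the spreading is ballistic.

For the scaling limit, introduce the KPZ scale $\ell$ and a lattice $\Lambda_t\subset\mathbb R^2$ of covolume $2\pi$:
\[
\ell=(2\chi^2t\sin\gamma)^{1/3},\qquad
\Lambda_t=\big\{\big(n/\ell,\ \ell(2\gamma n-2\pi n')\big):n,n'\in\Z\big\}.
\]
If $\gamma/\pi$ is badly approximable, the lattices $\Lambda_t$, $t\ge1$, form a relatively compact set.

\medskip\noindent\textsc{Theorem 3.} Let $\gamma/\pi$ be badly approximable, and let $t\to\infty$ along a sequence for which $\Lambda_t\to\Lambda$. Then
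\[
\ell^{-2}\,V\big(\lfloor vt+s\ell^2/\chi\rfloor,t\big)\longrightarrow g_\Lambda(s)
\]
locally uniformly in $s\in\mathbb R$. The function $g_\Lambda$ depends only on $\Lambda$, and not otherwise on $\gamma$ or $\rho$. It is even, strictly positive and $C^1$, and $g_\Lambda(s)-|s|\to0$ as $|s|\to\infty$.

\medskip
By (1.2), the profile of a weak helical domain wall converges weakly to $g_\Lambda'$. So the front has width of order $t^{2/3}$. If $\gamma/\pi$ is a quadratic irrational, its continued fraction is eventually periodic. Then $\Lambda_t$, and hence the rescaled variance, is asymptotically periodic in $\log t$.

For ASEP with positive rates, the order $t^{2/3}$ is a theorem of Bal\'azs and Sepp\"al\"ainen \cite{BS}. The limit law is due to Ferrari and Spohn \cite{FS} in the totally asymmetric case and to Aggarwal \cite{A} in general. In the quantum chain, KPZ scaling of $S$ has been observed numerically at $\Delta=1$ and infinite temperature \cite{LZP}. Airy statistics have been derived at the dilute edge of an expanding gas, by Fujimoto and Sasamoto \cite{FuS} for the folded chain and by Krajnik \cite{K} for partially filled reservoirs. Krajnik also finds that the leading particle of the fully polarized wall fluctuates on the ballistic scale when $\Delta\ne0$. Those edge laws come from the cubic saddle point of a single magnon, whereas our results hold at positive density. Anomalous transport has also been seen numerically in coherent scar states of a spin-1 chain \cite{MCFM}. We know of no earlier proof or prediction of Theorems 1--3.

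The theorems concern the variance in the helix and the linear response to a wall. They do not cover the fully polarized wall, and they do not give the full law of $J$. We expect $g_\Lambda$ to vary with $\Lambda$, and so to differ from the ASEP scaling function, but we do not prove this.

\subsection{Contour Deformations and a Series Expansion}

We follow the plan of \cite{STW}: a Bethe Ansatz formula, a deformation of contours to a series, and a saddle point analysis. Section 3 adapts the duality of Sch\"utz \cite{Sch} and the nested contours of Borodin, Corwin and Sasamoto \cite{BCS}. For $0<\tau<1$, closely related formulas are used in \cite{A}.

The main new step is in Section 4. We rotate the contours towards the saddle point and stop at angular distance of order $t^{-1/3}$ from it. The residues organize themselves according to the Euclidean algorithm for $\gamma/\pi$, and the result is an exact series for $V$ (Theorem 4). Its terms are indexed by the strings of Takahashi and Suzuki \cite{TS}, which also appear in the Plancherel formula of Babbitt and Gutkin \cite{BG}. No string hypothesis is assumed. These strings are also behind the arithmetic dependence on $\gamma$ found for the Drude weight and the polarized wall \cite{PI,CDV,St}.

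Sections 5 and 6 estimate the series. Appendix A bounds the trigonometric products in it. There we use cotangent sums, as is usual for Sudler products \cite{VM,AB}.

\section{XXZ Hamiltonian and the Spin Helix}

From now on $\gamma/\pi$ is irrational, and
\[
\tau=e^{2i\gamma},\qquad u=\frac{\rho}{1-\rho},\qquad T=2t\sin\gamma .
\]
In the normalization of \cite{STW}, the Hamiltonian is $H=\sum_j h_{j,j+1}$ with
\[
h_{j,j+1}=\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^++\tfrac\Delta2(\sigma_j^3\sigma_{j+1}^3-1).
\]
We work on the sites $[-L,L]$, put $N_x=\sum_{x<j\le L}\eta_j$, and let $L\to\infty$. For a local operator $O$, the evolution $O(t)=e^{iHt}Oe^{-iHt}$ converges in norm, locally uniformly in complex $t$ \cite{Ar}. The operator $N_x$ commutes with every term of $H$ except $h_{x,x+1}$. Hence $J(x,t)=N_x(t)-N_0$ converges as well.

A direct calculation gives $h_{j,j+1}\Omega=i\sin\gamma\,(\eta_{j+1}-\eta_j)\Omega$, so
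\[
H\Omega=i\sin\gamma\,(\eta_L-\eta_{-L})\Omega. \tag{2.1}
\]
Thus $\langle[H,O]\rangle=0$ for local $O$ and large $L$, and the helix is stationary. It is also invariant under a translation followed by a rotation about the third axis. The triangle inequality therefore gives
\begin{gather*}
V(x+x',t+t')^{1/2}\le V(x,t)^{1/2}+V(x',t')^{1/2},\tag{2.2}\\
\big|V(x,t)^{1/2}-(\chi|x-x'|)^{1/2}\big|\le V(x',t)^{1/2}\le V(x,t)^{1/2}+(\chi|x-x'|)^{1/2}.\tag{2.3}
\end{gather*}
Spin reversal combined with the reflection $j\mapsto1-j$ gives
\[
V_\rho(x,t)=V_{1-\rho}(-x,t).\tag{2.4}
\]
Since $J(x-1,t)=J(x,t)+\eta_x(t)$ and $\sum_xS(x,t)=\chi$,
\[
V(x,t)-V(x-1,t)=\sum_j\sgn(j-\tfrac12)\re S(x-j,t).
\]
This implies (1.1). It also implies (1.2), because differentiating the vector at site $j$ in $\rho_j$ multiplies it by $(\eta_j-\rho)/2\chi$.

Define
\[
\Phi(\beta)=\lim_{L\to\infty}\big\langle e^{-i\beta N_0}e^{i\beta N_x(t)}\big\rangle .
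\]
The operator here equals $e^{iH't}e^{-iHt}$ times the evolution of the local operator $e^{i\beta(N_x-N_0)}$, where $H'=e^{-i\beta N_0}He^{i\beta N_0}$ differs from $H$ on one bond. By the Dyson series, the limit is locally uniform in $(\beta,t)\in\mathbb C^2$. So $\Phi$ is entire in both variables, and
\[
V(x,t)=-\re\,(\log\Phi)''(0).\tag{2.5}
\]

For a function $f$ of the occupation numbers we have $i[H,f]\Omega=(\cL f)\Omega$. Here $\cL$ is the ASEP generator
\[
\cL f=\sum_j\big[p_+\eta_j(1-\eta_{j+1})+p_-\eta_{j+1}(1-\eta_j)\big]\big(f(\eta^{j,j+1})-f(\eta)\big),\qquad p_\pm=ie^{\mp i\gamma}.
\]
Note that $p_-/p_+=\tau$ and $p_+-p_-=2\sin\gamma$. If $O\Omega=f\Omega$ and $O$ commutes with $\eta_{\pm L}$, then (2.1) gives $[H,O-f]\Omega=0$. We may therefore iterate, and for each integer $m\ge1$ we obtain
\[
\partial_t^n\Phi(2\gamma m)\big|_{t=0}=\E_m\big[\cL^n\tau^{mN_x}\big],\qquad \E_m[G]:=\E\big[\tau^{-mN_0}G\big].\tag{2.6}
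\]
Here $\E$ is the Bernoulli product measure of density $\rho$, and $L$ is large in terms of $n$ and $x$.

\section{Bethe Ansatz Formula for $\Phi$}

\subsection{Duality}

For $X=\{x_1<\dots<x_m\}$ let $\mathsf D_X=\prod_i\eta_{x_i}\tau^{N_{x_i}}$. Let $[a,b]$ be a maximal block of consecutive points of $X$. In $\cL\mathsf D_X$, the bond $(a-1,a)$ contributes $p_+\mathsf D_{X'}-p_-\mathsf D_X$, where $X'$ has $a$ moved to $a-1$. The bond $(b,b+1)$ contributes $p_-\mathsf D_{X''}-p_+\mathsf D_X$, where $X''$ has $b$ moved to $b+1$. No other bonds contribute. Thus $\cL$ acts on $\mathsf D_X$ as the $m$-particle ASEP generator $\cL^*$, with reversed rates, acts on $X$ \cite{Sch}.

The Bethe functions of $\cL^*$ are
\[
\Psi_z(X)=\sum_{\sigma\in S_m}\prod_{i<j}\frac{z_{\sigma(i)}-\tau z_{\sigma(j)}}{z_{\sigma(i)}-z_{\sigma(j)}}
\prod_i\frac{uz_{\sigma(i)}}{1+uz_{\sigma(i)}}\,\xi(z_{\sigma(i)})^{x_i},
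\qquad \xi(z)=\frac{1+uz}{1+u\tau z}.
\]
Indeed, the two-particle boundary factor $1+\tau\xi(z_1)\xi(z_2)-(1+\tau)\xi(z_2)$ equals $\tau z_1-z_2$ times a symmetric function. The eigenvalue is
\[
2\sin\gamma\sum_i\Big(\frac1{1+uz_i}-\frac1{1+u\tau z_i}\Big).
\]
Whenever the geometric sums converge,
\[
\sum_{x<x_1<\dots<x_m}\Psi_z(X)=(\tau-1)^{-m}\prod_i\xi(z_i)^x .\tag{3.1}
\]
This is identity (1.6) of \cite{TW}. It follows by induction on $m$ from
\[
\sum_i\big(\xi(z_i)^{-1}-1\big)\prod_{j\ne i}\frac{z_i-\tau z_j}{z_i-z_j}=\prod_i\xi(z_i)^{-1}-1,
\]
which is the residue theorem for $(1+uz)^{-1}\prod_j(z-\tau z_j)/(z-z_j)$.

\subsection{The initial condition}

Let $\cC$ be a very small positively oriented circle about $-1/u$. Write $(\tau)_m=\prod_{j=1}^m(1-\tau^j)$ and
\[
d\mu(z)=\frac{dz}{2\pi i\,(\tau z-1)(z-1)},\qquad
B_l(z)=\frac{(z-\tau^{-l})(\tau z-1)}{(z-1)(\tau z-\tau^{-l})}.
\]

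\noindent\textsc{Lemma 3.1.} For every $X$,
\[
\E_m\mathsf D_X=(\tau)_m\sum_{l+k=m}\frac{(1-\tau)^l\tau^{-lk}}{(\tau)_l^2\,k!}\oint_{\cC^k}
\Psi_{(\tau^{-l},\dots,\tau^{-1},z_1,\dots,z_k)}(X)\prod_{i\ne j}\frac{z_i-z_j}{z_i-\tau z_j}\prod_iB_l(z_i)\,d\mu(z_i).
\]

\begin{proof}
Take very small radii $r_1>\dots>r_m$. Let $\Gamma_i$ consist of $\cC$ and the circles of radius $r_i$ about $\tau^{-1},\dots,\tau^{-(m-i+1)}$. Put $f_i(z)=\frac{uz}{1+uz}\xi(z)^{x_i}$. We evaluate in two ways the integral
\[
I=\oint_{\Gamma_1}\!\cdots\oint_{\Gamma_m}\prod_{i<j}\frac{z_j-z_i}{z_j-\tau z_i}\prod_if_i(z_i)\,d\mu(z_i).
\]

Let $x_a\le0<x_{a+1}$. For $i>a$ the function $f_i$ is analytic inside $\Gamma_i$, and we integrate $z_m,z_{m-1},\dots$ by residues inside. For $i\le a$ it is analytic and bounded outside $\Gamma_i$, and we then integrate $z_1,z_2,\dots$ by residues outside.

Suppose $l$ variables have been fixed at $\tau^{-1},\dots,\tau^{-l}$, and $j$ variables at $1,\dots,\tau^{j-1}$. The cross factors telescope, and the measure $d\mu$ of each remaining variable becomes
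\[
\frac{\tau^{-l-1}\,dz}{2\pi i\,(z-\tau^{-l-1})(z-\tau^j)} .
\]
Either pole contributes $1/(1-\tau^{l+j+1})$.

The only other poles met are at $z_i=z_{i'}/\tau$, with $i<i'\le a$ and $z_{i'}\in\cC$. The residue there is analytic in $z_{i'}$ inside $\cC$. Indeed, $f_i(z/\tau)f_{i'}(z)$ is regular at $-1/u$ because $x_i<x_{i'}$, and the poles at $z_{i'}=z_{i''}$ cancel against zeros of the cross factors. These residues therefore contribute nothing, and
\[
(\tau)_mI=\prod_{i\le a}f_i(\tau^{i-1})\prod_{i>a}f_i(\tau^{i-m-1}).
\]
The right side is $\E_m\mathsf D_X$, as one sees site by site from $\E\tau^{j\eta}=(1+u\tau^j)/(1+u)$ and $\E\eta\tau^{j\eta}=u\tau^j/(1+u)$.

For the second evaluation, go through $z_m,\dots,z_1$ in this order. Each variable either stays on $\cC$ or is fixed at the next of the points $\tau^{-1},\tau^{-2},\dots$. If $l$ variables are fixed in all, their residues give $1/(\tau)_l$. For pairs that are not both fixed, write
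\[
\frac{z_j-z_i}{z_j-\tau z_i}=\frac{(z_i-z_j)(z_j-z_i)}{(z_i-\tau z_j)(z_j-\tau z_i)}\cdot\frac{z_i-\tau z_j}{z_i-z_j}.
\]
The first factors give $\prod_{i\ne j}\frac{z_i-z_j}{z_i-\tau z_j}\prod_i\tau^{-l}B_l(z_i)$. Now sum over the positions of the fixed variables and symmetrize over the others. The second factors and the $f_i$ give $\Psi/k!$, because permutations that disturb the order $\tau^{-l},\dots,\tau^{-1}$ contribute zero to $\Psi$. We must only divide by $(\tau)_l/(1-\tau)^l$, which is the contribution of the fixed pairs to $\Psi$.
\end{proof}

\subsection{The formula}

Put $\kappa_m=|(\tau)_m|^2$ and
\[
F(z)=(1+uz)^x\exp\frac{T}{1+uz},\qquad
W_n(z)=\frac{F(z)}{F(\tau^nz)}\prod_{a=0}^{n-1}\frac{\tau^{a+1}z}{(1-\tau^{a+1}z)(\tau^az-1)} .
\]

\noindent\textsc{Proposition 3.2.} For $m\ge1$,
\[
\Phi(2\gamma m)=\sum_{l+k=m}\frac{\kappa_m}{\kappa_l}\frac{F(\tau^{-l})}{F(1)}\frac1{k!}\oint_{\cC^k}
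\det\Big[\frac{z_i}{z_i-\tau z_j}\Big]\prod_iB_l(z_i)W_1(z_i)\frac{dz_i}{2\pi iz_i}.
\]

\begin{proof}
Both sides are entire in $t$, so it suffices to compare Taylor coefficients. The $q$-binomial theorem gives
\[
(\tau)_m\sum_{x<x_1<\dots<x_m\le M}\mathsf D_X=\prod_{j=0}^{m-1}\big(\tau^{j+N_M}-\tau^{N_x}\big).
\]
Apply $\E_m\cL^n$ and let $M\to\infty$. A term containing $\tau^{jN_M}$ with $1\le j\le m$ is $O(|1-\rho+\rho\tau^{-j}|^M)$, which tends to zero. By duality,
\[
\E_m\cL^n\tau^{mN_x}=(-1)^m(\tau)_m\sum_{x_1>x}(\cL^*)^n\,\E_m\mathsf D_X .
\]
Insert Lemma 3.1 and use (3.1). The geometric sums converge, since $\xi$ is small on $\cC$ and $|\xi(\tau^{-j})\cdots\xi(\tau^{-1})|=|1+u\tau^{-j}|/(1+u)<1$. The result now follows from (2.6), the relation $(\tau)_m^2=(-1)^m\tau^{m(m+1)/2}\kappa_m$, and Cauchy's identity
\[
\det\Big[\frac{z_i}{z_i-\tau z_j}\Big]_{i,j\le k}=\frac{\tau^{k(k-1)/2}}{(1-\tau)^k}\prod_{i\ne j}\frac{z_i-z_j}{z_i-\tau z_j}.\qedhere
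\]
\end{proof}

\section{Contour Deformations}

\subsection{Strings}

A \emph{string} of length $n$ has a \emph{tail} $z$, a \emph{head} $z'=\tau^nz$, and \emph{interior points} $\tau z,\dots,\tau^{n-1}z$. Arguments are taken in $(-\pi,\pi]$. We use two kinds of families of strings.
\begin{itemize}
\item In a \emph{ray family} the tail runs over a ray $\arg z=\phi$, with measure $W_n(z)\,dz/(2\pi iz)$. The ray is oriented outwards if $\phi>0$ and inwards if $\phi<0$.
\item The \emph{pinned family} of length $l$ consists of the one string with tail $\tau^{-l}$ and head $1$. Its mass is
\[
\mu_l=\operatorname*{Res}_{z=\tau^{-l}}\frac{W_l(z)}z=\frac{1-\tau^l}{\kappa_l}\,\frac{F(\tau^{-l})}{F(1)} .
\]
\end{itemize}
For a finite collection $\cS$ of families put
\[
Z_m(\cS)=\sum_{r\ge1}\frac1{r!}\sum_{\substack{\mathcal F_1,\dots,\mathcal F_r\in\cS\\ n_1+\dots+n_r=m}}\int_{\mathcal F_1}\!\cdots\int_{\mathcal F_r}\det\Big[\frac{z_i}{z_i-z_j'}\Big]_{i,j\le r}.
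\]
The integrals converge because $W_n$ vanishes at $0$ and $\infty$. A term with two pinned strings has two equal columns and is zero. By Cauchy's identity, one pinned string can be removed from the determinant at the cost of the factor
\[
\frac1{1-\tau^l}\prod_i\frac{(z_i-\tau^{-l})(z_i'-1)}{(z_i-1)(z_i'-\tau^{-l})}.\tag{4.1}
\]

The rays will be chosen by the Euclidean algorithm. Start with the two \emph{members} $(n,\vartheta)=(1,2\gamma)$ and $(1,2\gamma-2\pi)$. At each step, \emph{retire} the member with the larger $|\vartheta|$ and replace it by the sum of the two. The two current members are called \emph{active}. Their angles have opposite signs, and every member satisfies $\tau^n=e^{i\vartheta}$.

Given $0<y<\pi$, run the algorithm until both active members have $|\vartheta|<2y$. Let $\cS_y$ consist of the following families:
\begin{itemize}
\item for each retired member, the ray family of length $n$ with tail angle $-\vartheta/2$;
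\item for each active member, the ray family of length $n$ with tail angle $-y\sgn\vartheta$;
\item the pinned families with $l\le m$ and $|\arg\tau^{-l}|<y$.
\end{itemize}
We exclude the countably many values of $y$ of the form $|\vartheta|/2$ or $|\arg\tau^j|$.

\subsection{Rotating the rays}

\textsc{Lemma 4.1.} We have $\Phi(2\gamma m)=\kappa_mZ_m(\cS_y)$. The interior points of an active string satisfy $|\arg z|>y$. Those of a retired string satisfy $|\arg z|>|\vartheta|/2$.

\begin{proof}
For $y$ close to $\pi$, open the circle $\cC$ into the two rays $\arg z=\pm y$. By (4.1), the identity is then Proposition 3.2. Now decrease $y$.

We first check the claim about interior points. The interior points of an active string rotate at the same speed as the side of the sector $|\arg z|\le y$ that carries its tail. They could enter the sector only through that side, so they never do. A new active string is made by joining two old ones, as in (a) below. Its junction is created on the other side of the sector and then moves away from it.

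It follows that interior points never meet the pole at $1$. Active heads lie inside the sector, so tails and heads never meet $-1/u$. They also never meet the rays of members retired earlier.

Two rules govern the remaining poles. First, when a ray is turned towards the positive axis, the old integral equals the new one minus the residues crossed. This holds for both orientations. Second, consider a pole $z_i=z_j'$ with $i\ne j$. Its residue in $z_i$ is \emph{minus} the integrand in which the strings $j$ and $i$ are joined into one. Its residue in $z_j$ is \emph{plus} that integrand. This follows by expanding the determinant and using $W_{n+n'}(z)=W_n(z)W_{n'}(\tau^nz)$. Poles are crossed in two situations.

(a) \emph{The value $2y$ reaches $|\vartheta|$ for an active member.} Put that family at its retired position and keep it there. Turn the other active family, so that its tails cross the heads of the first. If the two families contain $a$ and $b$ strings, then $c$ junctions can be made in $\binom ac\binom bc c!$ ways, and a joined string takes part in no further junction. Since
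\[
\frac1{a!\,b!}\binom ac\binom bc c!=\frac1{(a-c)!\,(b-c)!\,c!},
\]
the effect is to add the family of joined strings, with sign $+$. This is exactly the new active family.

(b) \emph{The tail of an active family, of length $n$, crosses $\tau^{-l}$ with $1\le l\le m$.} No interior point equals $1$, so $l\ge n$. The head crosses $\tau^{n-l}$, which lies in the sector. If $l>n$, this point is the tail of a pinned family in $\cS_y$. If $l=n$, it is the pole of $W_n$. In both cases the effect is to add the pinned family of length $l$ with mass $-\mu_l$. This cancels the pinned family whose tail is leaving the sector.

The two situations never occur together. Indeed, $\tau^{-l}=e^{\pm i\vartheta/2}$ would force $n=2l$ and an interior point equal to $1$. Hence $Z_m(\cS_y)$ does not depend on $y$.
\end{proof}

\subsection{Series expansion}

Let $\gamma/\pi=[0;a_1,a_2,\dots]$ have convergents $p_j/q_j$, with $q_{-1}=0$ and $q_0=1$. Put $\theta_j=2|q_j\gamma-p_j\pi|$, so that $\theta_{-1}=2\pi$. We use the standard facts
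\[
q_{j+1}\theta_j+q_j\theta_{j+1}=2\pi,\qquad \pi/q_{j+1}<\theta_j<2\pi/q_{j+1},\qquad q_{j+2}\ge2q_j .
\]
Apart from $(1,2\gamma)$, which we assign to level $0$, the members are
\[
n=q_{j-1}+iq_j,\qquad |\vartheta|=\theta_{j-1}-i\theta_j,\qquad 1\le i\le a_{j+1},\quad j\ge0 .
\]
We call $j$ the \emph{level}. Fix a large $K$ and choose an allowed value $y=y_*$ with
\[
\big|2y_*-\theta_K-\tfrac12\theta_{K+1}\big|\le\theta_{K+1}/100 .
\]
The active members then have lengths $q_K$ and $q_{K+1}$. The innermost retired rays have angles $\pm(\theta_K+\theta_{K+1})/2$.

Let $D(z)=2-z-z^{-1}$. For ray families $\mathcal F_1,\dots,\mathcal F_r$ of $\cS_{y_*}$ and $|\omega|=1$, define
\[
I_\omega(\mathcal F_1,\dots,\mathcal F_r)=\frac{F(\omega)}{F(1)}\int\!\cdots\!\int\det\Big[\frac{z_i}{z_i-z_j'}\Big]
\prod_{i=1}^r\frac{F(z_i)}{F(z_i')}\,\frac{1-\omega/z_i}{1-\omega/z_i'}\,
\frac{1}{\prod_{a=0}^{n_i-1}D(\tau^az_i)}\,\frac{dz_i}{2\pi iz_i}.
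\]
Write $k=n_1+\dots+n_r$. By Lemma 4.1 and (4.1), if $|\arg\tau^m|<y_*$ then
\[
\Phi(2\gamma m)=\frac{F(\tau^{-m})}{F(1)}+|1-\tau^m|^2\sum_{r\ge1}\frac1{r!}\sum_{\mathcal F_1,\dots,\mathcal F_r}\ \prod_{j=1}^{k-1}D(\tau^{m-j})\cdot I_{\tau^{k-m}} .\tag{4.2}
\]
The inner sum is restricted by $k\le m$ and $|\arg\tau^{k-m}|<y_*$.

\medskip\noindent\textsc{Theorem 4.} There is $b_0=b_0(\gamma,\rho)>0$ such that, for large $K$ and $0\le t\le b_0q_K^3$,
\[
V(x,t)=\chi(x-vt)-2\re R(x,t),
\]
where $R$ is the absolutely convergent series
\[
R(x,t)=\sum_{r\ge1}\frac1{r!}\sum_{\substack{\mathcal F_1,\dots,\mathcal F_r\\ |\arg\tau^k|<y_*}}\ \prod_{j=1}^{k-1}D(\tau^{j})\cdot I_{\tau^k}(\mathcal F_1,\dots,\mathcal F_r).\tag{4.3}
\]

\begin{proof}
Let $m\to\infty$ in (4.2) with $\tau^m\to1$. Sections 5.1 and 5.2 give a summable bound on the terms that is uniform in $m$, so the sum tends to $R$. Since $\Phi$ is analytic and $2\pi$-periodic,
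\[
\Phi(\beta)=F(e^{-i\beta})/F(1)+\beta^2R+O(\beta^3).
\]
The second derivative of $\log F(e^\zeta)$ at $\zeta=0$ is $\chi(x-vt)$. Now apply (2.5).
\end{proof}

\section{Steep Descent Contours}

To measure the partial quotients near level $j$, put
\[
A_j=\max_{1\le i\le j+4}\frac{2+a_i}{(j+5-i)^2}\ \ge3 .
\]
For a member $(n,\vartheta)$ of level $j$ write $A=A_j$ and $y=|\vartheta|/2$. Define
\[
\Pi(\lambda)=\prod_{a=1}^{n-1}\big|D(e^{\lambda-i\vartheta/2}\tau^a)\big|^{1/2}\quad(\lambda\in\mathbb R),
\qquad M(n)=\max_{|z|=1}\prod_{a=1}^n|1-z\tau^a| .
\]
Appendix A proves the following bounds, where $c_*>0$ is an absolute constant:
\begin{gather*}
M(n-1)=\Pi(0)\le\Pi(\lambda),\qquad M(n)\le A^Cy\,\Pi(0),\tag{5.1}\\
\prod_{a=1}^{n-1}\big|D(e^{\lambda+i\delta-i\vartheta/2}\tau^a)\big|^{1/2}\ge\cos(n\delta/2)\,\Pi(\lambda)\qquad(n|\delta|\le\pi),\tag{5.2}\\
\Pi(\lambda)^2\ge\tfrac14e^{c_*q_K|\lambda|}\,\Pi(0)^2\qquad(n\ge q_K).\tag{5.3}
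\end{gather*}
The letters $c,C$ denote positive constants depending on $\gamma$ and $\rho$, and on further parameters where indicated.

\subsection{A bound for each term}

We move the contours slightly in each integral $I_\omega$. All of them will have the form
\[
z=\exp\big(\lambda\pm i(y+\delta(\lambda))\big),\qquad\lambda\in\mathbb R .
\]

For a \emph{retired} family let $d=\frac1{10}\min\{y,\ \pi-y,\ 1/n,\ |y-y'|\}$, where $y'$ ranges over all other members. We allow any $1$-Lipschitz $\delta$ with $|\delta|\le d$. At level $j$ we have $2|y-y'|\ge\theta_{j+3}$, so $d\ge y/A^C$.

For an \emph{active} family let $d=\theta_{K+1}/20$. We rotate its ray through the angle $d$, in the direction that takes its head away from $\omega$. Then $\delta$ is a positive constant, and $q_{K+1}\theta_K\le2\pi$ gives $n\delta\le\pi-q_{K+1}\theta_{K+1}/6$. Hence $\cos(n\delta/2)\ge A^{-C}$. Again $d\ge y/A^C$.

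No poles are crossed, since in $I_\omega$ heads may pass through $1$ when $\omega\neq1$. On the new contours, each tail is at angular distance at least $d$ from all heads. Each head is at angular distance at least $d$ from $\omega$. Define the \emph{weight} of a family by
\[
\cW=A^{C}\int\frac{y}{|D(z)|}\,\frac{\Pi(0)^2}{\Pi(\lambda)^2}\,\Big|\frac{F(z)}{F(z')}\Big|\,d\lambda .
\]

\noindent\textsc{Lemma 5.1.} For a suitable $C$, each term of (4.2) or (4.3) satisfies
\[
\prod_{j=1}^{k-1}D(\cdot)\,|I_\omega|\le C\theta_{K+1}^{-2}\Big|\frac{F(\omega)}{F(1)}\Big|\,r^{r/2}\prod_{i=1}^r\cW_i .
\]
The corresponding bound holds pointwise for the integrands.

\begin{proof}
The product over $j$ is at most $M(k-1)^2$. Since $M$ is submultiplicative, (5.1) gives
\[
M(k-1)\le M(n_1-1)\prod_{i\ge2}M(n_i)\le C\theta_{K+1}^{-1}\prod_{i=1}^r\big(A^Cy\,\Pi(0)\big)_i .
\]
The entries in row $i$ of the determinant are at most $C/d_i$. By Hadamard's inequality the determinant is at most $r^{r/2}\prod_i(C/d_i)$. Also $|z-\omega|/|z'-\omega|\le1+Cy/d$. Finally, bound the interior factors from below by (5.2), and use $y/d\le A^C$.
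\end{proof}

\subsection{The spectral function}

Let $U(\lambda,\phi)=\log|F(e^{\lambda+i\phi})|$, which is even in $\phi$. With $\lambda'=\lambda+\log u$,
\[
\partial_\phi U=-\frac{\sin\phi}{2(\cosh\lambda'+\cos\phi)}\Big(x+\frac{T\sinh\lambda'}{\cosh\lambda'+\cos\phi}\Big).\tag{5.4}
\]
For small $\phi$ the bracket equals $x-vt+O(t|\lambda|+t\phi^2)$.

The point $\omega$ and the ends of the active strings have angles of modulus at most $\theta_K<2\pi/q_K$. The angle of an active tail exceeds that of its head in modulus by at least $\theta_{K+1}/3$. Integrating (5.4), and writing $(\cdot)_+$ for the positive part, we get
\begin{align*}
\log|F(\omega)/F(1)|&\le C(vt-x)_+q_K^{-2}+Ctq_K^{-4},\tag{5.5}\\
\log|F(z)/F(z')|&\le C(vt-x)_+q_K^{-2}+Ctq_K^{-4}+C_*tq_K^{-2}|\lambda|-\frac{c\,(x-vt)_+\theta_{K+1}^2}{\cosh\lambda}\tag{5.6}
\end{align*}
for active strings. Set $b_0=c_*/2C_*$. For $t\le b_0q_K^3$, the growth in (5.6) is beaten by (5.3), so the active weights are finite. With $\delta=0$ a retired string has $|F(z)/F(z')|=1$, so the retired weights are finite too. Since $\sum_r r^{r/2}w^r/r!$ converges for every $w$, this completes the proof of Theorem 4.

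\subsection{The retired strings}

Fix $B$, $S$ and $0<b<b_0$. For the rest of this section assume
\[
A_K\le B,\qquad b\,q_K^3\le t\le b_0q_K^3,\qquad |x-vt|\le St^{2/3},\qquad t\text{ large}.\tag{5.7}
\]
Constants may now depend on $B$ and $b$. Put $Y=yt^{1/3}$. At level $j\le K$ there are at most $CA_j$ members, and
\[
A_j\le B(K-j+1)^2,\qquad Y\ge c\,2^{(K-j)/2}.
\]
Therefore, for any fixed $C_1,c_1>0$,
\[
\sum_{\text{families}}A^{C_1}Y^{-c_1}\le C .\tag{5.8}
\]

Let $0\le\varepsilon\le1$. We choose contours that work simultaneously for all positions within $\varepsilon t^{2/3}$ of $x$. For these positions $\nu=x/T$ stays in a compact subset of $(-1,1)$. The bracket in (5.4) has the sign of
\[
G=\nu(\cosh\lambda'+\cos\phi)+\sinh\lambda',\qquad \partial_\lambda G\ge(1-|\nu|)\cosh\lambda' .
\]
So $G$ has a unique zero $\lambda_c(\phi,\nu)$, and $|G|\ge c\min(1,|\lambda-\lambda_c|)\cosh\lambda$. The function $\lambda_c$ is smooth, even in $\phi$, and zero at $(0,1-2\rho)$.

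For a retired family let $\lambda_0=\lambda_c(y,x/T)$. Let $e$ be the distance from $\lambda$ to the interval $|\lambda-\lambda_0|\le C_0\varepsilon t^{-1/3}$, and take
\[
\delta(\lambda)=\sgn(\lambda-\lambda_0)\min(c_0e,d).
\]
Here $C_0$ is large and $c_0$ is small. Suppose $e>0$ and $|\phi-y|\le|\delta|$. Then $\lambda-\lambda_c(\phi,\nu)$ has the sign of $\delta$ and modulus at least $e/2$. Integrating (5.4) from $y-\delta$ to $y+\delta$ gives
\[
|F(z)/F(z')|\le\exp\big(-c\,ty\,|\delta|\min(1,e)/\cosh\lambda\big).\tag{5.9}
\]

\noindent\textsc{Lemma 5.2.} Put $\hat e=et^{1/3}$. In the weight of a retired family, the region $e\le1$ contributes at most $A^C(\varepsilon Y^{-1}+Y^{-3/2})$. This remains true if the factor $(1+\hat e)^2$ is inserted. The region $e\ge1$ contributes at most $A^Ct^{-2/3}Y^{-1}$. The constants do not depend on $S$.

\begin{proof}
For $e\le1$ use $|D(z)|\ge cy^2$. The exponent in (5.9) is at most $-cY\hat e\min(\hat e,Y/A^C)$. The contribution is therefore at most
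\[
\frac{A^C}Y\Big(\varepsilon+\int_0^\infty(1+\hat e)^2e^{-cY\hat e\min(\hat e,Y/A^C)}\,d\hat e\Big)\le\frac{A^C}{Y}\big(\varepsilon+Y^{-1/2}\big),
\]
since $Y\ge c$. For $e\ge1$ we have $|\delta|\ge cd$. We also have $|D(z)|\ge c\cosh\lambda$, because $\lambda_0$ is small when $y$ is. The contribution is at most
\[
A^Cy\int e^{-c\,tyd/\cosh\lambda}\frac{d\lambda}{\cosh\lambda}\le\frac{A^C}{td}.\qedhere
\]
\end{proof}

\section{Asymptotic Analysis}

\subsection{Upper and lower bounds}

\textsc{Proposition 6.1.} Assume (5.7). There are $c,C>0$, depending on $\gamma,\rho,B,b,S$, such that
\[
c\,t^{2/3}\le V(x,t)\le Ct^{2/3}.
\]
Moreover, for $0<\varepsilon\le1$ and every integer $0\le h\le\varepsilon t^{2/3}$,
\[
|V(x+h,t)+V(x-h,t)-2V(x,t)|\le Ct^{2/3}\big(\varepsilon^{5/4}+t^{-1/18}\big).\tag{6.1}
\]

\begin{proof}
\emph{Upper bound.} By (5.5), the factor $F(\omega)/F(1)$ is bounded. By (5.3) and (5.6), the integrand of an active weight is at most $Cq_Ke^{-cq_K|\lambda|}$. By Lemma 5.2 and (5.8), the retired weights have a bounded sum. Since $\theta_{K+1}^{-2}\le Ct^{2/3}$, Lemma 5.1 gives $|R|\le Ct^{2/3}$. Now apply Theorem 4.

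\emph{Second differences.} An integrand of (4.3) depends on $x$ only through $\Xi^x$, where
\[
\Xi=\frac{1+u\omega}{1+u}\prod_i\frac{1+uz_i}{1+uz_i'} .
\]
For any branch of the logarithm,
\[
|\Xi^h+\Xi^{-h}-2|\le2\min\big(1,|h\log\Xi|^2\big)\big(|\Xi|^h+|\Xi|^{-h}\big).
\]
The last factor only replaces $x$ by $x\pm h$, and our contours were chosen to allow this.

Let $\psi(\zeta)=\log(1+ue^\zeta)-\rho\zeta$, so that $\psi'(0)=0$. Suppose first that $\sum_i|\vartheta_i|<\pi$. Then $\arg\omega=\sum_i\vartheta_i$, the linear terms cancel, and
\[
\log\Xi=\psi(\log\omega)-\psi(0)+\sum_i\big(\psi(\log z_i)-\psi(\log z_i')\big).
\]
The first difference is $O(y_*^2)$. By the midpoint rule, the $i$th summand is $O\big(y_i(|\lambda_i|+|\delta_i|+y_i^2)\big)$. Put $E=hy(|\lambda|+|\delta|+y^2)+y$ for each string. Then
\[
\min\big(1,|h\log\Xi|^2\big)\le C\varepsilon^2+Cr\sum_i\min(1,E_i^2).
\]
This also holds when $\sum_i|\vartheta_i|\ge\pi$, because the right side is then bounded below.

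By Lemma 5.1, it remains to bound the sum of the weights with the factor $\min(1,E^2)$ inserted. For an active family, $E\le C\varepsilon(1+q_K|\lambda|)+Ct^{-1/3}$. This contributes $O(\varepsilon^2+t^{-2/3})$.

For a retired family, $|\lambda_0|\le C(y^2+t^{-1/3})$. Hence $E\le C\varepsilon Y(1+\hat e)+CY^3t^{-1/3}$. By Lemma 5.2, these families contribute at most
\[
\sum A^C\Big[\big(\varepsilon Y^{-1}+Y^{-3/2}\big)\big(\min(1,\varepsilon^2Y^2)+Y^{1/2}t^{-1/18}\big)+t^{-2/3}Y^{-1}\Big].
\]
Bound the minimum by $(\varepsilon Y)^{1/2}$ where it multiplies $\varepsilon Y^{-1}$, and by $(\varepsilon Y)^{5/4}$ where it multiplies $Y^{-3/2}$. Then (5.8) gives (6.1).

\emph{Lower bound.} Let $h=\lfloor\varepsilon t^{2/3}\rfloor$ and suppose $V(x,t)\le\chi h/16$. By (2.3), $V(x\pm h,t)\ge9\chi h/16$. The left side of (6.1) is then at least $\chi h$. This is impossible if $\varepsilon$ is a small enough constant and $t$ is large.
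\end{proof}

\begin{proof}[Proof of Theorem 1]
The numbers $A_K$ and $q_{K+1}/q_K$ are bounded. So for suitable $B$ and $b$, every large $t$ satisfies the first two conditions of (5.7) for some $K$. Proposition 6.1 gives $V(\lfloor vt\rfloor,t)\le Ct^{2/3}$. By (2.3), this gives the upper bound for all $x$. It also gives the lower bound for $|x-vt|\ge St^{2/3}$, once $S$ is large. Proposition 6.1 covers the remaining $x$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We use three classical facts \cite[Ch.~3]{EW}. The Gauss measure is equivalent to Lebesgue measure. Under it the partial quotients extend to a stationary ergodic sequence $(a_i)_{i\in\Z}$ with $\mathbb P(a_0>n)=O(1/n)$. Finally, $K^{-1}\log q_K$ has a positive finite limit almost surely.

By Borel--Cantelli, $\sup_{i\ge1}(2+a_{5-i})/i^2$ is finite almost surely. So it is at most some $B$ with positive probability. By the ergodic theorem, for almost every $\gamma$ the indices $K$ with $A_K\le B$ have positive density. Consecutive such indices $K<K'$ then satisfy $\log q_{K'}/\log q_K\to1$.

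Write $V_t=V(\lfloor vt\rfloor,t)$. By Proposition 6.1, $V_t\asymp t^{2/3}$ on the intervals $[\frac12b_0q_K^3,\,b_0q_K^3]$ belonging to these indices. For any large $t$ there are integers $j,j'=t^{o(1)}$ such that $t/j$ and $j't$ lie in such intervals. By (2.2),
\[
V_t^{1/2}\le jV_{t/j}^{1/2}+j^{1/2},\qquad V_{j't}^{1/2}\le j'V_t^{1/2}+j'^{1/2}.
\]
Hence $V_t=t^{2/3+o(1)}$.
\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem 3]
\emph{The families.} Since $\gamma/\pi$ is badly approximable, $\Lambda$ has no nonzero vector on either axis. Choose a basis $f,f'$ of $\Lambda$ with
\[
0<f_1<f_1',\qquad f_2f_2'<0,\qquad |f_2|>|f_2'|,
\]
and with $f_1$ large. Such bases exist, as limits of pairs of consecutive convergents. Conversely, the nearby bases of $\Lambda_t$ are the rescaled members of lengths $q_K$ and $q_{K+1}$ for some $K=K(t)$. This is because these inequalities characterize consecutive convergents.

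We apply Theorem 4 with this $K$; (5.7) holds because $f_1$ is large. Choose $y_*$ so that $\ell y_*$ converges to a number that is not the second coordinate of a vector of $\Lambda$. Running the Euclidean algorithm backwards, we see that each rescaled retired member $(n/\ell,\ell\vartheta)$ converges to a vector of $\Lambda$ determined by $f$ and $f'$.

Take $\varepsilon=0$ in Section 5.3. The rescaled contours converge. The bounds of Section 5 provide a summable and integrable majorant, apart from the regions $e\ge1$, which are negligible. It is therefore enough to show that each integrand of $\ell^{-2}R$ converges pointwise.

\emph{The integrands.} Write $z_i=e^{\zeta_i/\ell}$. With $x=\lfloor vt+s\ell^2/\chi\rfloor$, Taylor expansion gives
\[
\log F(e^{\zeta/\ell})=c_0(t)+c_1(t)\zeta+\tfrac s2\zeta^2+\tfrac13\zeta^3+o(1).
\]
The terms with $c_0$ and $c_1$ cancel in $\frac{F(\omega)}{F(1)}\prod_i\frac{F(z_i)}{F(z_i')}$, because $\arg\omega=\sum_i\vartheta_i$ for large $t$. The determinant times the differentials converges. So do the factors $(1-\omega/z_i)/(1-\omega/z_i')$.

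Let $k_i=n_1+\dots+n_i$. The $r$ factors $D(z_i)^{-1}$ and the $r-1$ factors $D(\tau^{k_i})$, $i<r$, together give $\ell^2$ times a convergent quantity. The remaining factors form the products
\[
\prod_{a=1}^{n_i-1}\frac{D(\tau^{k_{i-1}}\tau^a)}{D(z_i\tau^a)},
\]
in which $\tau^{k_{i-1}}$ and $z_i$ are within $O(1/\ell)$ of $1$. Let $\phi_a=\arg\tau^a$, and fix a large $L$ that is not the second coordinate of a vector of $\Lambda$. The factors with $|\phi_a|\le L/\ell$ converge to a finite product indexed by the points of $\Lambda$ in a rectangle. The logarithm of the other factors is
\[
O(\ell^{-1})\Big|\sum\cot(\phi_a/2)\Big|+O(\ell^{-2})\sum\phi_a^{-2}=O\Big(\frac{\log L}L\Big)
\]
by Lemma A.2(b), uniformly in $t$. So the products converge.

Thus $\ell^{-2}R$ converges to a series $R_\Lambda(s)$, and $g_\Lambda(s)=s-2\re R_\Lambda(s)$. The limiting integrands depend only on $\Lambda$ and $s$. By Cauchy's theorem, the constant $c_0$ used in the contours does not affect the integrals.

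\emph{Properties.} By (2.3) the convergence is locally uniform and $g_\Lambda$ is continuous. By (2.4) it is even, and by Theorem 1 it is positive. By (6.1) its second differences with step $\varepsilon$ are locally $O(\varepsilon^{5/4})$, so it is $C^1$.

For $s\ge0$, the bounds (5.5), (5.6) and Lemma 5.2 are uniform in $s$ in the limit $t\to\infty$. As $s\to+\infty$, each limiting weight tends to zero. For an active family this follows from the last term of (5.6). For a retired family, (5.9) confines $\ell\lambda$ to a bounded distance from $\ell\lambda_0\to-s/2$, up to integrable tails. There $\ell^2|D(z)|\to\infty$ as $s\to\infty$. By (5.8) and dominated convergence, $R_\Lambda(s)\to0$.
\end{proof}

\appendix
\section{Products Along Strings}

We use two standard properties of $q_j$ consecutive points of an orbit of $z\mapsto\tau z$. They are $\pi/q_j$-separated in angle, and they meet every arc of length $4\pi/q_j$. We also use the Denjoy--Koksma inequality \cite[Ch.~VI]{He}: if a function on the circle has mean zero, its sum over such points is bounded in modulus by its total variation.

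\medskip\noindent\textsc{Lemma A.1.} The first part of (5.1) holds, and so do (5.2) and (5.3).

\begin{proof}
Write $e^{-i\vartheta/2}\tau^a=e^{i\phi_a}$. Every member is eventually retired, so by Lemma 4.1 we may take $y<\phi_a<2\pi-y$ for $0<a<n$. Expand
\[
P(w)=\prod_{a=1}^{n-1}(1-we^{i\phi_a})=\sum_{a=0}^{n-1}c_aw^a .
\]
The $q$-binomial theorem and $\tau^n=e^{i\vartheta}$ give
\[
\frac{c_a}{c_{a-1}}=\frac{\sin\frac12(\phi_a-\vartheta/2)}{\sin\frac12(\phi_a+\vartheta/2)}>0 .
\]
So all the coefficients are positive, and $c_a=c_{n-1-a}$. Hence $M(n-1)=P(1)=\Pi(0)$.

The product in (5.2) is the modulus of $\sum_ac_a\exp\big((a-\frac{n-1}2)(\lambda+i\delta)\big)$. Taking the real part proves (5.2).

Finally,
\[
\frac{\Pi(\lambda)^2}{\Pi(0)^2}=\prod_{a=1}^{n-1}\Big(1+\frac{\sinh^2(\lambda/2)}{\sin^2(\phi_a/2)}\Big)\ge1 .
\]
Let $n\ge q_K$. If $|\lambda|\le\pi$, at least $q_K|\lambda|/2\pi-2$ interior points lie within angle $|\lambda|$ of $1$, and each gives a factor at least $2$. If $|\lambda|>\pi$, every factor is at least $e^{|\lambda|/2}$. This proves (5.3).
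\end{proof}

\noindent\textsc{Lemma A.2.} Let $e^{i\phi_1},\dots,e^{i\phi_n}$ be consecutive points of an orbit, with $|\phi_a|\le\pi$.

(a) If $n<q_j$ and all $|\phi_a|\ge1/q_j$, then $\big|\sum_a\cot(\phi_a/2)\big|\le Cq_j\log A_j$.

(b) If $\gamma/\pi$ is badly approximable, $n=O(\ell)$ and $L\ge2$, then
\[
\sum_{|\phi_a|>L/\ell}\cot(\phi_a/2)=O\Big(\frac{\ell\log L}{L}\Big),\qquad\sum_{|\phi_a|>L/\ell}\phi_a^{-2}=O\Big(\frac{\ell^2}L\Big).
\]

\begin{proof}
Let $\psi_i$ be the restriction of $\cot(\phi/2)$ to $1/q_i\le|\phi|<1/q_{i-1}$. It is odd and has variation $O(q_i)$.

Split the orbit segment greedily into blocks whose lengths are denominators $q_{i'}$, longest first. There are at most $a_{i'+1}$ blocks of length $q_{i'}$. By Denjoy--Koksma, each block with $i'\ge i$ contributes $O(q_i)$ to the sum of $\psi_i$. The other blocks form a segment of fewer than $q_i$ points. By separation, this segment contributes $O(q_i\log(2+a_i))$.

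In case (a) the total is at most a constant times
\[
\sum_{i\le j}q_i\Big(\log(2+a_i)+\sum_{i\le i'<j}a_{i'+1}\Big)\le Cq_j\log A_j+C\sum_{i'<j}a_{i'+1}q_{i'}\le Cq_j\log A_j .
\]

In case (b), apply the same argument to the restrictions of the $\psi_i$ to $|\phi|>L/\ell$. Only indices with $q_i\le C\ell/L$ occur. Each contributes $O(q_i\log(2+\ell/q_i))$, which gives the first bound. The second holds because the points are $c/\ell$-separated.
\end{proof}

\noindent\textsc{Lemma A.3.} For every member, $M(n)\le A^Cy\,\Pi(0)$.

\begin{proof}
We may assume that the level $j$ is large. Then $n\ge q_j$ and $|\vartheta|<2\pi/q_j$.

Let $w_a=z\tau^a$ with $|z|=1$. Let $a_*\le n$ be the last index with $|\arg w_{a_*}|\le8/q_j$. Then $n-a_*<q_j$.

Rotate the block $w_{a_*+1},\dots,w_n$ continuously through the angle $-\vartheta$. It becomes $w_{a_*+1-n},\dots,w_0$, and it stays at angular distance at least $1/q_j$ from $1$ throughout. The derivative of $\log|1-e^{i\phi}|$ is $\frac12\cot(\phi/2)$. So by Lemma A.2(a), the product of $|1-w_a|$ over the block changes by a factor at most $A_j^C$.

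The points $w_{a_*+1-n},\dots,w_{a_*-1}$ are $n-1$ consecutive points of the orbit. Hence
\[
\prod_{a=1}^n|1-w_a|\le\frac8{q_j}\,A_j^C\,M(n-1).
\]
Finally, $M(n-1)=\Pi(0)$ by Lemma A.1, and $y\ge\theta_{j+1}/2\ge1/(q_jA_j^C)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} A.~Aggarwal, Current fluctuations of the stationary ASEP and six-vertex model, \emph{Duke Math. J.} 167 (2018), 269--384.
\bibitem{AB} C.~Aistleitner and B.~Borda, Quantum invariants of hyperbolic knots and extreme values of trigonometric products, \emph{Math. Z.} 302 (2022).
\bibitem{Ar} H.~Araki, Gibbs states of a one dimensional quantum lattice, \emph{Comm. Math. Phys.} 14 (1969), 120--157.
\bibitem{BG} D.~Babbitt and E.~Gutkin, The Plancherel formula for the infinite XXZ Heisenberg spin chain, \emph{Lett. Math. Phys.} 20 (1990), 91--99.
\bibitem{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, \emph{Ann. of Math.} 171 (2010), 1237--1265.
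\bibitem{BCS} A.~Borodin, I.~Corwin and T.~Sasamoto, From duality to determinants for $q$-TASEP and ASEP, \emph{Ann. Probab.} 42 (2014), 2314--2382.
\bibitem{CDV} M.~Collura, A.~De~Luca and J.~Viti, Analytic solution of the domain wall non-equilibrium stationary state, arXiv:1707.06218.
\bibitem{EW} M.~Einsiedler and T.~Ward, \emph{Ergodic Theory with a View towards Number Theory}, Springer, 2011.
\bibitem{FS} P.~L.~Ferrari and H.~Spohn, Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process, \emph{Comm. Math. Phys.} 265 (2006), 1--44.
\bibitem{FuS} K.~Fujimoto and T.~Sasamoto, Quantum transport in interacting spin chains: exact derivation of the GUE Tracy--Widom distribution, preprint (2024).
\bibitem{GZ} Ya.~I.~Granovskii and A.~S.~Zhedanov, Periodic structures on a quantum spin chain, \emph{Sov. Phys. JETP} 62 (1985).
\bibitem{GS} L.-H.~Gwa and H.~Spohn, Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation, \emph{Phys. Rev. A} 46 (1992), 844--854.
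\bibitem{He} M.~Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.
\bibitem{J} P.~N.~Jepsen et al., Long-lived phantom helix states in Heisenberg quantum magnets, \emph{Nature Phys.} 18 (2022), 899.
\bibitem{K} \v Z.~Krajnik, Edge fluctuations in quantum spin chains, arXiv:2612.05902.
\bibitem{LZP} M.~Ljubotina, M.~\v Znidari\v c and T.~Prosen, Kardar--Parisi--Zhang physics in the quantum Heisenberg magnet, \emph{Phys. Rev. Lett.} 122 (2019), 210602.
\bibitem{MCFM} G.~Morettini, L.~Capizzi, M.~Fagotti and L.~Mazza, Transport in a system with a tower of quantum many-body scars, arXiv:2502.10387.
\bibitem{PZK} V.~Popkov, X.~Zhang and A.~Kl\"umper, Phantom Bethe excitations and spin helix eigenstates in integrable periodic and open spin chains, arXiv:2102.03295.
\bibitem{PI} T.~Prosen and E.~Ilievski, Families of quasilocal conservation laws and quantum spin transport, \emph{Phys. Rev. Lett.} 111 (2013), 057203.
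\bibitem{STW} A.~Saenz, C.~A.~Tracy and H.~Widom, Domain walls in the Heisenberg-Ising spin-$\frac12$ chain, arXiv:2202.07695.
\bibitem{Sch} G.~M.~Sch\"utz, Duality relations for asymmetric exclusion processes, \emph{J. Stat. Phys.} 86 (1997), 1265--1287.
\bibitem{St} J.-M.~St\'ephan, Return probability after a quench from a domain wall initial state in the spin-1/2 XXZ chain, arXiv:1707.06625.
\bibitem{TS} M.~Takahashi and M.~Suzuki, One-dimensional anisotropic Heisenberg model at finite temperatures, \emph{Prog. Theor. Phys.} 48 (1972), 2187--2209.
\bibitem{TW} C.~A.~Tracy and H.~Widom, Integral formulas for the asymmetric simple exclusion process, \emph{Comm. Math. Phys.} 279 (2008), 815--844.
\bibitem{VM} P.~Verschueren and B.~Mestel, Growth of the Sudler product of sines at the golden rotation number, \emph{J. Math. Anal. Appl.} 433 (2016), 200--226.
\end{thebibliography}
\end{document}
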